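\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\BBE}{\mathbb{E}}
\newcommand{\BFP}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\title{Embedding degenerate graphs with optimal dependence on the density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an $N$-vertex graph in which a fixed graph $F$ has density $\gamma$ contains every $d$-degenerate graph that is homomorphic to $F$ and has at most $\gamma^{C(d+\log(1/\gamma))}N$ vertices, where $C$ depends only on $F$. In particular, for large $N$ it contains a blow-up of $F$ of order $\Omega(\log N/\log(1/\gamma))$. This determines the dependence on $\gamma$ in Nikiforov's theorem for every graph $F$. We also find the correct dependence on the number of colors in the Burr--Erd\H{o}s problem for graphs of bounded chromatic number and large degeneracy.
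\end{abstract}

\section{Introduction} \label{sec:intro}

A graph $H$ \emph{embeds} into a graph $G$ if $G$ has a subgraph isomorphic to $H$. A basic problem of extremal graph theory is to decide how large a graph must embed into $G$ when all we know about $G$ is a density. For bipartite $H$ the answer is well understood. By the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, an $N$-vertex graph of edge density $\gamma$ contains $K_{t,t}$ with $t$ of order $\log N/\log(1/\gamma)$. Call a graph \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. Following work of Alon, Krivelevich and Sudakov \cite{AKS}, Kostochka and Sudakov \cite{KoSu}, and Fox and Sudakov \cite{FoSu}, Lee \cite{Lee17} showed that such a graph contains every $d$-degenerate bipartite graph on $n$ vertices whenever $\gamma^{-cd^2}\le n\le \gamma^{cd}N$. Random graphs show that both theorems are tight up to constant factors in $t$ and $d$.

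When $H$ has chromatic number $r\ge3$, the natural hypothesis is that $G$ has many copies of $K_r$. Here even complete multipartite graphs $H$ have been a problem. The \emph{blow-up} $F[t]$ of a graph $F$ is obtained by replacing each vertex with an independent set of size $t$ and each edge with a complete bipartite graph. Nikiforov \cite{Nik1, Nik2} proved that if an $r$-vertex graph $F$ has density $\gamma$ in $G$, then $G$ contains $F[t]$ with $t\ge c_F(\gamma)\log N$. His bound $c_F(\gamma)\ge\gamma^{r^2}$ was improved by R\"odl and Schacht \cite{RoSc} and by Fox, Luo and Wigderson \cite{FLW}, but it remained a power of $\gamma$, whereas random graphs only give $c_F(\gamma)=O(1/\log(1/\gamma))$. Gir\~ao, Hunter and Wigderson \cite{GHW} closed this exponential gap for triangle-free $F$. To our knowledge it has remained open for every graph that contains a triangle.

Degenerate graphs of higher chromatic number have mostly been embedded under other hypotheses. Lee \cite{Lee15} proved an almost-spanning blow-up lemma for degenerate graphs of small bandwidth, in hosts whose parts are pairwise $(\varepsilon,\delta)$-dense. He then proved \cite{Lee17} the conjecture of Burr and Erd\H{o}s \cite{BuEr} that degenerate graphs have linear Ramsey numbers. Chen and Lin \cite{ChLi} recently improved his bound to $2^{O(dr)}n$ for $d$-degenerate $r$-colorable graphs on $n$ vertices. Dragani\'c and Sudakov \cite{DrSu} showed that many cliques of order $4\Delta$ force every graph of maximum degree $\Delta$ and suitable linear size.

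\medskip

Our main theorem needs only the density of one fixed graph. For a graph $F$ on $[r]$ and sets $V_1,\dots,V_r\subseteq V(G)$, the \emph{density of $F$ across $(V_i)_{i\in[r]}$} is the proportion of tuples $(x_1,\dots,x_r)\in V_1\times\dots\times V_r$ in which $x_i$ and $x_j$ are adjacent for all $\{i,j\}\in E(F)$. The sets need not be disjoint. If all of them equal $V(G)$, we speak of the \emph{density of $F$ in $G$}.

\begin{thm} \label{thm:main}
For every $r\ge2$ there is a constant $C=O(r^9)$ such that the following holds for all positive integers $d,n$ and all $0<\gamma\le\frac12$. Let $F$ be a graph on $[r]$, and suppose that $F$ has density at least $\gamma$ across sets $V_1,\dots,V_r\subseteq V(G)$ of size
\[
	N\ge \gamma^{-C(d+\log(1/\gamma))}\,n .
\]
Let $H$ be a $d$-degenerate graph on $n$ vertices with a homomorphism $h:H\to F$. Then there is an embedding of $H$ into $G$ that maps each vertex $v$ into $V_{h(v)}$.
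\end{thm}

For $F=K_r$ this applies to all $d$-degenerate $r$-colorable graphs, with no condition on their maximum degree or bandwidth. When $d\ge\log(1/\gamma)$, the bound is $\gamma^{-O_r(d)}n$, and this is best possible. Indeed, suppose that $F$ has $e\ge1$ edges, and take the random graph $G(N,p)$ with $p=\gamma^{1/e}$ and $N$ large. It has $F$-density $(1+o(1))\gamma$. Any $d$ of its vertices have $(1+o(1))\gamma^{d/e}N$ common neighbors, so it contains no $K_{d,m}$ with $m\ge2\gamma^{d/e}N$.

The first application settles the dependence on $\gamma$ in Nikiforov's theorem.

\begin{thm} \label{thm:nikiforov}
For every $r\ge2$ there is $c>0$ such that the following holds whenever $e^{-c\sqrt{\log N}}\le\gamma\le\frac12$. If an $r$-vertex graph $F$ has density at least $\gamma$ in an $N$-vertex graph $G$, then $G$ contains $F[t]$ with
\[
	t=\left\lfloor \frac{c\log N}{\log(1/\gamma)}\right\rfloor .
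\]
Moreover, any one prescribed class of the blow-up can be taken to have size $\lfloor\sqrt N\rfloor$.
\end{thm}

The same random graph contains no $K_{t,t}$ with $t>2e\log N/\log(1/\gamma)$. Thus Theorem~\ref{thm:nikiforov} is tight up to the value of $c$ for every $F$ with at least one edge.

The second application is to Ramsey theory. Let $r_k(H)$ be the least $M$ such that every $k$-coloring of the edges of $K_M$ contains a monochromatic copy of $H$.

\begin{thm} \label{thm:ramsey}
For every $r\ge2$ there is $C$, and for every $r,k\ge2$ there is $A$, such that every $d$-degenerate $r$-colorable graph $H$ on $n$ vertices satisfies $r_k(H)\le A\,k^{Cd}\,n$.
\end{thm}

A random coloring gives $r_k(K_{d,n-d})\ge(1-o(1))k^dn$. Hence, for fixed $r$ and for $d$ large in terms of $k$, the best constant in the Burr--Erd\H{o}s problem is $k^{\Theta_r(d)}$, just as for bipartite graphs. By comparison, the usual neighborhood-chasing argument gives an exponent that grows linearly in $k$, already for $H=K_3[t]$. Polynomial dependence on $k$ was proved in \cite{GHW} for large blow-ups of triangle-free graphs.

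The third application is an Erd\H{o}s--Stone theorem for degenerate graphs. For $H=K_r[t]$ and fixed $r$, it recovers the order of magnitude $t=\Omega(\log N/\log(1/\varepsilon))$ in the theorem of Chv\'atal and Szemer\'edi \cite{ChSz}.

\begin{thm} \label{thm:erdos_stone}
For every $r\ge2$ there is $C$ such that the following holds for all $0<\varepsilon\le\frac12$. Every graph with $N\ge\varepsilon^{-C(d+\log(1/\varepsilon))}n$ vertices and at least $(1-\frac1{r-1}+\varepsilon)\frac{N^2}{2}$ edges contains all $d$-degenerate $r$-colorable graphs on $n$ vertices.
\end{thm}

Section~\ref{sec:outline} explains the ideas of the proof and where they come from. In Section~\ref{sec:blowups} we prove the central result, a lower bound on the density of $F[t]$ in terms of the density of $F$. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:degenerate} and the three applications in Section~\ref{sec:application}. Section~\ref{sec:remarks} lists some problems that our method leaves open.

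\medskip

\noindent\textbf{Notation}.
We write $[m]=\{1,\dots,m\}$, and logarithms are natural. All measures are nonnegative and live on finite sets, so integrals are finite sums. For a function $w$ and a measure $\mu$, the measure with density $w$ with respect to $\mu$ is denoted by $w\mu$. For a random variable $X$ we write $\|X\|_k=(\BBE|X|^k)^{1/k}$.

\section{Outline of the Proof} \label{sec:outline}

Suppose that $F$ is a triangle of density $\gamma$ across $V_1,V_2,V_3$, and that $t$ is large. We first want to show that $F[t]$ has density at least $\gamma^{O(t^2)}$. H\"older's inequality only gives $\gamma^{t^3}$.

Choose a random $t$-tuple $X$ in $V_1$, and let $U_2\subseteq V_2$ and $U_3\subseteq V_3$ be its common neighborhoods. We would be done if these sets had relative size $\gamma^{O(t)}$ and edge density $\gamma^{O(1)}$ between them. A pair $(y,z)$ lands in $U_2\times U_3$ with probability proportional to the $t$-th power of its codegree in $V_1$. So if adjacent pairs have slightly smaller codegrees than non-adjacent pairs, then almost all edges disappear. We need the codegrees to be equal up to a relative error of $O(\log(1/\gamma)/t)$, and we can afford to shrink the parts only by a factor $\gamma^{O(t)}$. We proceed as follows.

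\begin{itemize}
  \setlength{\itemsep}{1pt} \setlength{\parskip}{0pt}
  \setlength{\parsep}{0pt}
\item[1.] Put weights on the vertices so as to maximize the weighted number of copies of $F$, subject to the weights having $L^s$-norm one, where $s=1+\Theta(1/t)$. Then weight each edge by the copies of $F$ through it.
\item[2.] The weighted bipartite graphs obtained in this way are exactly regular, and by maximality they all satisfy a hypercontractive inequality. This bounds high moments of the codegrees from above, with the required precision.
\item[3.] Codegrees are inner products, and inner products of independent identically distributed vectors have nonnegative moments. This turns the upper bound into a lower bound, valid outside a set of pairs that is much smaller than the set of edges.
\item[4.] Sample $X$ from the weights. The density of the rest of $F$ survives in the common neighborhood of $X$, so we can choose new weights there and repeat.
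\end{itemize}

The maximum in Step 1 is a partite form of the $p$-spectral radius (see \cite{KLM14}). The positivity argument in Step 3, and the decoupling inequality that accompanies it, come from the work of Kelley and Meka \cite{KeMe} and of Kelley, Lovett and Meka \cite{KLM24}. Filmus, Hatami, Hosseini and Kelman \cite{FHHK} used these ideas to count subgraphs in hosts that are assumed to be suitably spread. What Step 1 adds is that all the pairs become spread and regular at once, at an optimal cost, starting from nothing but the density of $F$.

To pass from blow-ups to degenerate graphs, we take a uniformly random copy of $F[2d]$ and embed $H$ greedily at random into the common neighborhoods of its classes. This is a form of the two-sided dependent random choice of \cite{AKS, KoSu}. We control the process through moments of the reciprocal sizes of the candidate sets, an idea due to Lee \cite{Lee17}.

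\section{Blow-ups} \label{sec:blowups}

Throughout this section, fix a graph $G$ and integers $r,t\ge2$. For a graph $F$ on $[m]$, let $\ind_F(x_1,\dots,x_m)$ be $1$ if $x_i$ and $x_j$ are adjacent in $G$ for all $\{i,j\}\in E(F)$, and $0$ otherwise. For measures $\mu_1,\dots,\mu_m$ on $V(G)$, define
\[
	\kappa(F;\mu_1,\dots,\mu_m)=\int \ind_F\,d\mu_1\cdots d\mu_m .
\]
Let $\tau(F;\mu_1,\dots,\mu_m)$ be the same quantity for $F[t]$, where each of the $t$ copies of vertex $i$ receives the measure $\mu_i$. In each $\mu_i$, the quantity $\kappa$ is homogeneous of degree $1$ and $\tau$ is homogeneous of degree $t$. We write $F-1$ for the graph obtained from $F$ by deleting vertex $1$.

The following lemma carries out Steps 1--3 of the outline.

\begin{lem} \label{lem:weights}
Let $F$ be a graph on $[m]$, where $2\le m\le r$, and let $\mu_1,\dots,\mu_m$ be probability measures with $\kappa(F;\mu_1,\dots,\mu_m)\ge\gamma>0$. Let $q$ be an even integer and $\ell$ an integer with $\ell\ge q\ge\log(1/\gamma)+1$. Put $L=(41r)^2$ and $\Lambda=4r^2L\ell$. Then there are probability measures $\pi_i=w_i\mu_i$ for $i\in[m]$, and functions $R_i:\supp\pi_1\times\supp\pi_i\to[0,\infty)$ for $2\le i\le m$, with the following properties.
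\begin{itemize}
  \setlength{\itemsep}{1pt} \setlength{\parskip}{0pt}
  \setlength{\parsep}{0pt}
\item[(i)] $w_i\le\gamma^{-\Lambda}$ and $R_i(x,y)\le\gamma^{-1}(w_1(x)w_i(y))^{-1/\Lambda}$. Moreover, $R_i(x,y)=0$ if $\{1,i\}\in E(F)$ and $x,y$ are not adjacent.
\item[(ii)] $\kappa(F-1;\pi_2,\dots,\pi_m)\ge\gamma^{\Lambda/(\Lambda-1)}$.
\end{itemize}
Furthermore, if $y_2,\dots,y_m$ are chosen independently from $\pi_2,\dots,\pi_m$ and
\[
	c=c(y_2,\dots,y_m)=\int\prod_{i=2}^mR_i(x,y_i)\,d\pi_1(x),
\]
then
\begin{itemize}
  \setlength{\itemsep}{1pt} \setlength{\parskip}{0pt}
  \setlength{\parsep}{0pt}
\item[(iii)] $\BBE[c^k]\le\gamma^{-k/(L\ell)}$ for all integers $2\le k\le L\ell$, and
\item[(iv)] $\BFP(c<e^{-q/\ell})\le re^{-q}$.
\end{itemize}
\end{lem}

We postpone the proof to Section~\ref{sec:weights} and first use the lemma to count blow-ups.

\begin{thm} \label{thm:count}
Let $F$ be a graph on $[r]$, let $\mu_1,\dots,\mu_r$ be probability measures on $V(G)$, and let $\lambda\ge r$. If $\kappa(F;\mu_1,\dots,\mu_r)\ge e^{-\lambda}$, then
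\[
	\tau(F;\mu_1,\dots,\mu_r)\ge\exp\left(-10^6r^7\lambda t(t+\lambda)\right).
\]
\end{thm}
\begin{proof}
Let $q$ be an even integer with $6\lambda\le q\le7\lambda$, and put $\ell=7rt+q$. Define $L$ and $\Lambda$ as in Lemma~\ref{lem:weights}, and note that $\Lambda\le5\cdot10^4r^5(t+\lambda)$. For $m\in[r]$ let
\[
	\gamma_m=e^{-\lambda-3(r-m)\lambda/r}\ge e^{-4\lambda}
	\qquad\text{and}\qquad
	\tau_m=e^{-12(m-1)r\lambda t\Lambda}.
\]
We show by induction on $m$ that for every graph $F$ on $[m]$ and all probability measures $\mu_1,\dots,\mu_m$, the inequality $\kappa(F;\mu_1,\dots,\mu_m)\ge\gamma_m$ implies $\tau(F;\mu_1,\dots,\mu_m)\ge\tau_m$. The case $m=r$ gives the theorem, and the case $m=1$ is trivial.

Let $m\ge2$, and apply Lemma~\ref{lem:weights} with $\gamma=\gamma_m$. Let $X=(x_1,\dots,x_t)$ consist of $t$ independent samples from $\pi_1$. For $2\le i\le m$, define the random measure
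\[
	\nu_i=\Big(\prod_{a=1}^tR_i(x_a,\cdot)\Big)\pi_i .
\]
Let $Z$ be the product of the total masses of $\nu_2,\dots,\nu_m$, and let $Y=\kappa(F-1;\nu_2,\dots,\nu_m)$, so that $0\le Y\le Z$. Integrating over $X$ first, we find
\[
	\BBE[Z]=\int c^t\,d\pi_2\cdots d\pi_m
	\qquad\text{and}\qquad
	\BBE[Y]=\int\ind_{F-1}\,c^t\,d\pi_2\cdots d\pi_m .
\]
Property (iii) gives $\BBE[Z]\le e^{4\lambda t/(L\ell)}\le e^{\lambda/(4r)}$. By Property (ii), the set on which $\ind_{F-1}=1$ has measure at least $\gamma e^{-\lambda/(4r)}\ge e^{-5\lambda}$. The exceptional set in Property (iv) has measure at most $re^{-6\lambda}\le\frac12e^{-5\lambda}$, and outside it we have $c^t\ge e^{-qt/\ell}\ge e^{-\lambda/r}$. Therefore
\[
	\BBE[Y]\ge\tfrac12\gamma e^{-5\lambda/(4r)} .
\]
Since $\gamma_{m-1}=\gamma e^{-3\lambda/r}$ and $e^{-3\lambda/(2r)}\le\frac14$, it follows that
\[
	\tfrac12\BBE[Y]\ge\gamma_{m-1}e^{\lambda/(4r)}\ge\gamma_{m-1}\BBE[Z].
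\]
Let $\mathcal E$ be the event that $Z>0$ and $Y\ge\gamma_{m-1}Z$. The complement of $\mathcal E$ contributes at most $\gamma_{m-1}\BBE[Z]$ to $\BBE[Y]$. Hence
\[
	\BBE[Z\ind_{\mathcal E}]\ge\BBE[Y\ind_{\mathcal E}]\ge\tfrac12\BBE[Y]\ge\gamma_{m-1}\ge e^{-4\lambda}.
\]
On $\mathcal E$, the induction hypothesis applies to $F-1$ and the normalizations of $\nu_2,\dots,\nu_m$. By homogeneity and Jensen's inequality,
\begin{equation} \label{eq:lower}
	\BBE\big[\tau(F-1;\nu_2,\dots,\nu_m)\big]\ge\BBE[Z^t\ind_{\mathcal E}]\,\tau_{m-1}\ge e^{-4\lambda t}\tau_{m-1}.
\end{equation}

It remains to compare the left-hand side with $\tau(F;\mu_1,\dots,\mu_m)$. It is an integral over $x_a$ and $y_{i,b}$, for $a,b\in[t]$ and $2\le i\le m$, with respect to the original measures $\mu_i$. The integrand is the indicator function of $(F-1)[t]$ multiplied by
\[
	\prod_{a}w_1(x_a)\prod_{i,b}w_i(y_{i,b})\prod_{a,i,b}R_i(x_a,y_{i,b}).
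\]
By Property (i), the integrand vanishes unless the variables form a homomorphic copy of $F[t]$, and it is always at most
\[
	\gamma^{-(m-1)t^2}\prod_aw_1(x_a)^{1-(m-1)t/\Lambda}\prod_{i,b}w_i(y_{i,b})^{1-t/\Lambda}
	\le\gamma^{-rt^2-rt\Lambda}.
\]
Here we used that $w_i\le\gamma^{-\Lambda}$ and that the exponents of the $w_i$ lie in $[0,1]$. Together with \eqref{eq:lower}, this gives
\[
	\tau(F;\mu_1,\dots,\mu_m)\ge e^{-4\lambda(rt^2+rt\Lambda+t)}\tau_{m-1}\ge e^{-12r\lambda t\Lambda}\tau_{m-1}=\tau_m. \qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weights}} \label{sec:weights}

\subsubsection{The extremal weights}

Let $s=\Lambda/(\Lambda-1)$ be the exponent conjugate to $\Lambda$. Choose nonnegative functions $f_i$ on $\supp\mu_i$ that maximize
\[
	M=\int\ind_F(x_1,\dots,x_m)\prod_{i=1}^mf_i(x_i)\,d\mu_1\cdots d\mu_m
\]
subject to $\|f_i\|_{L^s(\mu_i)}=1$ for all $i$. The maximum exists by compactness, and constant functions show that $M\ge\gamma$. Note that $\int f_i\,d\mu_i\le1$. Define $w_i=f_i^s$ and $\pi_i=w_i\mu_i$, so that each $\pi_i$ is a probability measure.

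Let $h_i(x_i)$ be the integral of $\ind_F\prod_{j\ne i}f_j$ over all the variables other than $x_i$. Then $0\le h_i\le1$. The function $f_i$ maximizes $\int f_ih_i\,d\mu_i$ on the nonnegative part of the unit sphere of $L^s(\mu_i)$, and the maximum is $M$. By the equality case of H\"older's inequality,
\begin{equation} \label{eq:lagrange}
	h_i=Mf_i^{s-1}=Mw_i^{1/\Lambda}.
\end{equation}
In particular $w_i\le M^{-\Lambda}\le\gamma^{-\Lambda}$.

Let $\pi$ be the probability measure with density $M^{-1}\ind_F\prod_if_i$ with respect to $\mu_1\times\dots\times\mu_m$. By \eqref{eq:lagrange}, its $i$-th marginal is $M^{-1}f_ih_i\mu_i=\pi_i$. Define $R_i$ to be the density, with respect to $\pi_1\times\pi_i$, of the marginal of $\pi$ on the coordinates $1$ and $i$. Then
\begin{equation} \label{eq:regular}
	\int R_i(x,y)\,d\pi_1(x)=1\qquad\text{for all }y\in\supp\pi_i .
\end{equation}
Integrating out the other coordinates gives a factor of at most $1$, so
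\[
	R_i(x,y)\le\frac{f_1(x)f_i(y)}{Mw_1(x)w_i(y)}\le\gamma^{-1}(w_1(x)w_i(y))^{-1/\Lambda}.
\]
Clearly $R_i$ vanishes on non-adjacent pairs if $\{1,i\}\in E(F)$. This proves Property (i). Raising the last inequality to the power $\Lambda$ and integrating, we also obtain
\begin{equation} \label{eq:norm}
	\|R_i\|_{L^\Lambda(\pi_1\times\pi_i)}\le\gamma^{-1}.
\end{equation}
Property (ii) holds because, by Jensen's inequality,
\[
	\gamma^s\le M^s\le\Big(\int\ind_{F-1}\prod_{i=2}^mf_i\,d\mu_2\cdots d\mu_m\Big)^s\le\kappa(F-1;\pi_2,\dots,\pi_m).
\]

Finally, let $g$ and $g'$ be nonnegative functions. Replace $f_1$ by $f_1g$ and $f_i$ by $f_ig'$ in the definition of $M$. Maximality and homogeneity give
\[
	\int g(x)R_i(x,y)g'(y)\,d\pi_1(x)\,d\pi_i(y)
	\le\|f_1g\|_{L^s(\mu_1)}\|f_ig'\|_{L^s(\mu_i)}
	=\|g\|_{L^s(\pi_1)}\|g'\|_{L^s(\pi_i)}.
\]
By duality, every nonnegative $g$ satisfies the hypercontractive inequality
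\begin{equation} \label{eq:hyper}
	\Big\|\int g(x)R_i(x,\cdot)\,d\pi_1(x)\Big\|_{L^\Lambda(\pi_i)}\le\|g\|_{L^s(\pi_1)}.
\end{equation}

\subsubsection{Upper bounds on codegrees}

Property (iii) is a special case of the following claim. The general case will be needed for Property (iv).

\begin{claim} \label{clm:upper}
Let $1\le p\le2r$, and let $i_1,\dots,i_p\in\{2,\dots,m\}$ be indices, not necessarily distinct. Choose $z_j$ from $\pi_{i_j}$ independently for $j\in[p]$. Then for all integers $2\le k\le L\ell$,
\[
	\BBE\Big[\Big(\int\prod_{j=1}^pR_{i_j}(x,z_j)\,d\pi_1(x)\Big)^k\Big]\le\gamma^{-k/(L\ell)}.
\]
\end{claim}
\begin{proof}
Write $D_p$ for the integral inside the expectation. We show by induction that $\|D_p\|_k\le\gamma^{-p(p-1)/\Lambda}$. This suffices, since $p(p-1)/\Lambda\le1/(L\ell)$. By \eqref{eq:regular} we have $D_1=1$.

For $p\ge2$, let $g(x)=\prod_{j<p}R_{i_j}(x,z_j)$, so that $\|g\|_{L^1(\pi_1)}=D_{p-1}$. Put $\theta=2/\Lambda$, so that $\frac1s=(1-\theta)+\frac\theta2$. Condition on $z_1,\dots,z_{p-1}$. As $k\le\Lambda$, inequality \eqref{eq:hyper} and the log-convexity of norms give
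\[
	\BBE_{z_p}[D_p^k]\le\|g\|_{L^s(\pi_1)}^k\le D_{p-1}^{k(1-\theta)}\|g\|_{L^2(\pi_1)}^{k\theta}.
\]
Since $k\ge2$ and $k(p-1)\le\Lambda$, H\"older's inequality and \eqref{eq:norm} imply that
\[
	\BBE\big[\|g\|_{L^2(\pi_1)}^k\big]\le\BBE\int g^k\,d\pi_1
	\le\prod_{j<p}\|R_{i_j}\|^k_{L^{k(p-1)}(\pi_1\times\pi_{i_j})}\le\gamma^{-k(p-1)}.
\]
A further application of H\"older's inequality yields
\[
	\|D_p\|_k\le\|D_{p-1}\|_k^{1-\theta}\,\gamma^{-(p-1)\theta}
	\le\gamma^{-(p-1)(p-2)/\Lambda-2(p-1)/\Lambda}=\gamma^{-p(p-1)/\Lambda}. \qedhere
\]
\end{proof}

\subsubsection{Lower bounds on codegrees}

The next proposition contains the two ideas that we take from \cite{KeMe, KLM24}.

\begin{prop} \label{prop:positivity}
Let $a$ and $b$ be independent random vectors, taking finitely many values in a real inner product space. Let $a'$ and $b'$ be independent copies of them, and let $q$ be a positive even integer.
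\begin{itemize}
  \setlength{\itemsep}{1pt} \setlength{\parskip}{0pt}
  \setlength{\parsep}{0pt}
\item[(a)] $\|\langle a,b\rangle\|_q^2\le\|\langle a,a'\rangle\|_q\,\|\langle b,b'\rangle\|_q$.
\item[(b)] If $k\ge q$ is an integer and $\BBE[(1+\langle a,a'\rangle)^k]\le e^{Aq}$, then $\|\langle a,a'\rangle\|_q\le e^Aq/k$.
\end{itemize}
\end{prop}
\begin{proof}
For every $j\ge0$, independence gives $\BBE[\langle a,b\rangle^j]=\langle\BBE[a^{\otimes j}],\BBE[b^{\otimes j}]\rangle$. Part (a) is therefore the Cauchy--Schwarz inequality for $j=q$. The same identity shows that $\BBE[\langle a,a'\rangle^j]\ge0$ for every $j$. Expanding by the binomial theorem and keeping a single term, we get
\[
	e^{Aq}\ge\binom kq\BBE[\langle a,a'\rangle^q]\ge\Big(\frac kq\Big)^q\BBE[\langle a,a'\rangle^q],
\]
which is Part (b).
\end{proof}

We now prove Property (iv). All inner products are taken in $L^2(\pi_1)$. For $2\le j\le m$ let
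\[
	g_j=\prod_{i=2}^jR_i(\cdot,y_i)\qquad\text{and}\qquad c_j=\int g_j\,d\pi_1 .
\]
Thus $c_2=1$ by \eqref{eq:regular}, and $c_m=c$. Fix $j$ with $3\le j\le m$, and let $\mathcal A$ be the event that $c_{j-1}\ge e^{-q/\ell}$. Define
\[
	a=\begin{cases}g_{j-1}/c_{j-1}-1&\text{if $\mathcal A$ holds},\\ 0&\text{otherwise},\end{cases}
	\qquad\text{and}\qquad b=R_j(\cdot,y_j)-1 .
\]
These random functions are independent, and both have integral zero with respect to $\pi_1$. Consequently
\begin{equation} \label{eq:ratio}
	c_j=c_{j-1}\big(1+\langle a,b\rangle\big)\qquad\text{on }\mathcal A .
\end{equation}

Let primes denote independent copies. We have $1+\langle b,b'\rangle=\langle R_j(\cdot,y_j),R_j(\cdot,y_j')\rangle$. By Claim~\ref{clm:upper}, the $(L\ell)$-th moment of this quantity is at most $\gamma^{-1}\le e^q$. Proposition~\ref{prop:positivity}(b) gives
\[
	\|\langle b,b'\rangle\|_q\le\frac{eq}{L\ell}.
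\]
If both $\mathcal A$ and $\mathcal A'$ hold, then
\[
	0\le1+\langle a,a'\rangle=\frac{\langle g_{j-1},g_{j-1}'\rangle}{c_{j-1}c_{j-1}'}\le e^{2q/\ell}\langle g_{j-1},g_{j-1}'\rangle ,
\]
and otherwise $1+\langle a,a'\rangle=1$. Apply Claim~\ref{clm:upper} with $p=2(j-2)$ and $k=\ell$. Since $q\ge\log(1/\gamma)+1$, we obtain
\[
	\BBE\big[(1+\langle a,a'\rangle)^\ell\big]\le1+e^{2q}\gamma^{-1}\le e^{3q}.
\]
Hence $\|\langle a,a'\rangle\|_q\le e^3q/\ell$ by Proposition~\ref{prop:positivity}(b). Part (a) of the proposition now gives
\[
	\|\langle a,b\rangle\|_q\le\frac{e^2q}{\sqrt L\,\ell}=\frac{e^2q}{41r\ell}.
\]
As $e^3<41/2$, Markov's inequality shows that $|\langle a,b\rangle|\le q/(2r\ell)$ with probability at least $1-e^{-q}$.

With probability at least $1-re^{-q}$, this last bound holds for all $3\le j\le m$. In that case we claim that $c_j\ge e^{-jq/(r\ell)}$ for every $2\le j\le m$. This is true for $j=2$. If it is true for $j-1$, then the event $\mathcal A$ defined for $j$ holds, and \eqref{eq:ratio} gives
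\[
	c_j\ge c_{j-1}\Big(1-\frac q{2r\ell}\Big)\ge c_{j-1}e^{-q/(r\ell)},
\]
because $1-x\ge e^{-2x}$ for $0\le x\le\frac12$. Thus $c=c_m\ge e^{-q/\ell}$. This proves Property (iv) and completes the proof of Lemma~\ref{lem:weights}. \qed

\section{Degenerate graphs} \label{sec:degenerate}

The following lemma turns a lower bound on the density of one blow-up into an embedding of every degenerate graph. In the density of $F[t]$ across $(V_i)_{i\in[r]}$, all $t$ copies of vertex $i$ range over $V_i$.

\begin{lem} \label{lem:embedding}
Let $d\ge2$, let $F$ be a graph on $[r]$, and let $V_1,\dots,V_r\subseteq V(G)$ be sets of size $N$ across which $F[2d]$ has density at least $\tau>0$. Put $B=2\tau^{-1/d}$, and suppose that
\[
	N\ge\max\{40B^2n,\ (100dr)^4\}.
\]
If $H$ is a $d$-degenerate graph on $n$ vertices and $h:H\to F$ is a homomorphism, then $H$ has an embedding $f$ into $G$ with $f(v)\in V_{h(v)}$ for all $v$.
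\end{lem}
\begin{proof}
Put $t=2d$. Choose $T=(T_1,\dots,T_r)\in V_1^t\times\dots\times V_r^t$ uniformly at random among the tuples in which $T_i$ is completely joined to $T_j$ for all $\{i,j\}\in E(F)$. Each outcome has probability at most $\tau^{-1}N^{-rt}$. For $j\in[r]$ and a tuple $Q$ of vertices, let $L_j(T,Q)$ be the set of vertices of $V_j$ that are adjacent to every vertex of $Q$ and to every vertex of each $T_i$ with $\{i,j\}\in E(F)$. This set does not depend on $T_j$.

Order $V(H)$ so that each vertex has at most $d$ earlier neighbors, and define $f$ in this order. When $v$ is reached, let $Q_v$ be the tuple of images of its earlier neighbors, and let $L_v=L_{h(v)}(T,Q_v)$. If at least half of the vertices of $L_v$ are unused, choose $f(v)$ uniformly among them. Otherwise choose $f(v)$ uniformly from all of $L_v$.

Every earlier neighbor $u$ of $v$ has $\{h(u),h(v)\}\in E(F)$, so $f(u)$ is adjacent to all of $T_{h(v)}$. Therefore $L_v$ contains every vertex of $T_{h(v)}$, and the process never stops. The resulting map $f$ is a homomorphism with $f(v)\in V_{h(v)}$. Put $\omega_v=N/|L_v|\ge1$. This number is determined before $f(v)$ is chosen, and for every vertex $x$,
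\begin{equation} \label{eq:spread}
	\BFP\big(f(v)=x\mid T\text{ and the earlier choices}\big)\le\frac{2\omega_v}{N}.
\end{equation}

We first show by induction along the order that
\begin{equation} \label{eq:moment}
	\|\omega_v\|_d\le B\qquad\text{for all }v .
\end{equation}
Let $u_1,\dots,u_p$ be the earlier neighbors of $v$, let $j=h(v)$, and put $\Pi=\prod_{i=1}^p2\omega_{u_i}$. Applying \eqref{eq:spread} to $u_1,\dots,u_p$, from the latest to the earliest, we see that
\[
	\BBE\big[\ind_{Q_v=Q}\,\Pi^{-1}\mid T\big]\le N^{-p}
\]
for each of the $N^p$ tuples $Q\in V_{h(u_1)}\times\dots\times V_{h(u_p)}$. The left-hand side is zero unless $T_j\in L_j(T,Q)^t$. Hence
\[
	\BBE\big[\omega_v^t\,\Pi^{-1}\big]
	\le\frac1{\tau N^{rt}}\cdot\frac1{N^p}\sum_Q\ \sum_{(T_i)_{i\ne j}}\ \sum_{T_j\in L_j(T,Q)^t}\Big(\frac N{|L_j(T,Q)|}\Big)^t\le\frac1\tau ,
\]
since the innermost sum is at most $N^t$. H\"older's inequality and the induction hypothesis give $\BBE[\Pi]\le(2B)^p\le(2B)^d$. By the Cauchy--Schwarz inequality,
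\[
	\BBE[\omega_v^d]\le\BBE\big[\omega_v^{2d}\,\Pi^{-1}\big]^{1/2}\,\BBE[\Pi]^{1/2}\le\Big(\frac{2^d}\tau\Big)^{1/2}B^{d/2}=B^d .
\]
This proves \eqref{eq:moment}.

Let $\mathcal G$ be the event that $\sum_v\omega_v^2\le4nB^2$. As $d\ge2$, inequality \eqref{eq:moment} and Markov's inequality give $\BFP(\mathcal G)\ge\frac34$. On $\mathcal G$ we have
\begin{equation} \label{eq:good}
	\sum_v\omega_v\le2nB\le\frac N{20}
	\qquad\text{and}\qquad
	|L_v|\ge\frac N{2B\sqrt n}\ge\sqrt N\quad\text{for all }v .
\end{equation}

It remains to show that no set $L_v$ becomes half full. Condition on $T$, and fix a set $S\subseteq V(G)$. Let $X_S$ be the number of vertices $u$ with $f(u)\in S$, and let $p_u$ be the conditional probability that $f(u)\in S$, given the earlier choices. The partial products of $\prod_u2^{\ind_{f(u)\in S}}/(1+p_u)$ form a martingale with mean $1$. On $\mathcal G$ we have $\sum_up_u\le|S|/10$, by \eqref{eq:spread} and \eqref{eq:good}. So Markov's inequality gives
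\[
	\BFP\big(\mathcal G\text{ holds and }X_S\ge|S|/2\mid T\big)\le2^{-|S|/2}e^{|S|/10}\le e^{-|S|/5}.
\]
Apply this to every set $S=L_j(T,Q)$ of size at least $\sqrt N$, where $Q$ has at most $d$ entries, all in $\bigcup_iV_i$. There are at most $r(rN+1)^d$ such sets, and
\[
	\log\big(r(rN+1)^d\big)\le r+d(r+\log N)\le6drN^{1/4}\le\sqrt N/10 .
\]
The sum of the above probabilities over these sets is thus at most $e^{-\sqrt N/10}<\frac12$. Hence, with positive probability, $\mathcal G$ holds and $X_{L_v}<|L_v|/2$ for every $v$. In that case every image was chosen among unused vertices, and $f$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At the cost of doubling $C$, we may assume that $d\ge2$. Let $\mu_i$ be the uniform probability measure on $V_i$, and put $\lambda=2r\log(1/\gamma)$. Then $\lambda\ge r$ and $\kappa(F;\mu_1,\dots,\mu_r)\ge e^{-\lambda}$. By Theorem~\ref{thm:count} with $t=2d$, we may apply Lemma~\ref{lem:embedding} with
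\[
	B=2\exp\big(2\cdot10^6r^7\lambda(2d+\lambda)\big).
\]
For a suitable $C=O(r^9)$, both $40B^2$ and $(100dr)^4$ are at most $\gamma^{-C(d+\log(1/\gamma))}$. So the condition on $N$ in the lemma holds, and the theorem follows.
\end{proof}

\section{Applications} \label{sec:application}

In this section $C_0=C_0(r)$ denotes the constant from Theorem~\ref{thm:main}.

\subsection{Nikiforov's theorem and the Erd\H{o}s--Stone theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nikiforov}]
Put $\lambda=\log(1/\gamma)$. The hypothesis says that $\log2\le\lambda\le c\sqrt{\log N}$. So if $c$ is small in terms of $r$, then $N$ is large and $1\le t\le\log N$. Let $H$ be the blow-up of $F$ in which the prescribed class has size $\lfloor\sqrt N\rfloor$ and all other classes have size $t$. Ordering the large class last shows that $H$ is $rt$-degenerate. It has at most $N^{2/3}$ vertices, and for small $c$,
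\[
	C_0\lambda(rt+\lambda)\le C_0(rc+c^2)\log N\le\tfrac13\log N .
\]
Theorem~\ref{thm:main}, with $V_i=V(G)$ for all $i$, shows that $G$ contains $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erdos_stone}]
We use the following form of the Moon--Moser inequality (see \cite{LoSi}): if $0<x\le\frac1{r-1}$, then in every $N$-vertex graph with at least $(1-x)N^2/2$ edges, $K_r$ has density at least $\prod_{j=1}^{r-1}(1-jx)$. For $x=\frac1{r-1}-\varepsilon$, the last factor is $(r-1)\varepsilon$ and every other factor is at least $\frac1{r-1}$. The density is therefore at least $\varepsilon r^{-r}\ge\varepsilon^{r^2+1}$. Now apply Theorem~\ref{thm:main} with $F=K_r$ and $\gamma=\varepsilon^{r^2+1}$.
\end{proof}

\subsection{Ramsey theory}

As in \cite{Lee15}, call a pair of sets $(X,Y)$ \emph{$(\varepsilon,\delta)$-dense} if all subsets $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|\ge\varepsilon|X|$ and $|Y'|\ge\varepsilon|Y|$ have at least $\delta|X'||Y'|$ edges between them. In the next statement, the parameter $\varepsilon$ does not depend on the degeneracy.

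\begin{cor} \label{cor:dense}
Let $0<\delta\le\frac12$ and $\varepsilon\le\delta^r/(2r)$. Let $V_1,\dots,V_r$ be pairwise $(\varepsilon,\delta)$-dense sets in a graph $G$, each of size $N\ge\delta^{-C_0r^4(d+\log(1/\delta))}n$. Then $G$ contains every $d$-degenerate $r$-colorable graph on $n$ vertices.
\end{cor}
\begin{proof}
Choose $x_1\in V_1,\dots,x_r\in V_r$ in turn so that they form a clique and, after $j$ steps, the chosen vertices have at least $\delta^jN$ common neighbors in each later set. At step $j$, each later set rules out fewer than $\varepsilon N$ vertices. This leaves at least $\delta^{j-1}N-r\varepsilon N\ge\delta^{j-1}N/2$ choices. So $K_r$ has density at least $2^{-r}\delta^{r(r-1)/2}\ge\delta^{r^2}$ across $(V_i)_{i\in[r]}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Put $R=r_k(K_r)$, $\delta=\frac1{2k}$ and $\varepsilon=\min\{\delta^r/(2r),1/(4R^2)\}$. By the multicolor regularity lemma (see \cite{KoSi}), there is $K=K(k,r)$ with the following property. Every $k$-coloring of the edges of $K_M$, where $M\ge K$, has $m\ge R$ disjoint vertex sets of a common size $N\ge M/K$, such that all but at most $\varepsilon m^2$ pairs of these sets are $\varepsilon$-regular in every color.

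A random choice of $R$ of the sets contains at most $2\varepsilon R^2<1$ irregular pairs in expectation, so some choice contains none. Label each pair in this choice by a color that has density at least $1/k$ in it. By the definition of $R$, there are $r$ sets all of whose pairs have the same label. In that color they are pairwise $(\varepsilon,\delta)$-dense. Since $\delta\ge k^{-2}$, Corollary~\ref{cor:dense} gives a monochromatic copy of $H$ as soon as
\[
	M\ge Kk^{2C_0r^4(d+2\log k)}n .
\]
This proves the theorem with $C=2C_0r^4$ and $A=Kk^{2C\log k}$.
\end{proof}

\section{Remarks} \label{sec:remarks}

We do not know whether the term $\log(1/\gamma)$ in the exponent of Theorem~\ref{thm:main} can be removed. It enters through the requirement $\ell\ge q>\log(1/\gamma)$ in Lemma~\ref{lem:weights}, and it matters only when $d<\log(1/\gamma)$. Removing it would extend Theorem~\ref{thm:nikiforov} to polynomially small densities. It would imply, for example, that a $K_3[t]$-free graph on $N$ vertices has $O(N^{3-c/t})$ triangles.

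We have made no attempt to optimize the dependence on $r$. For two colors our bounds are weaker in $r$ than the bound $2^{O(dr)}n$ of Chen and Lin \cite{ChLi}. In particular, this paper does not decide whether every $d$-degenerate graph on $n$ vertices has Ramsey number at most $2^{O(d)}n$.

Lemma~\ref{lem:weights} relies on the fact that a copy of $F$ is determined by conditions on pairs of vertices. Some such input is needed, since in a random $3$-uniform hypergraph of density $\gamma$, the blow-up of order $t$ of a single edge has density about $\gamma^{t^3}$. It would be interesting to know whether extremal weights on pairs, in place of vertices, lead to a version of Nikiforov's theorem for $3$-uniform hypergraphs.

\end{document}
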